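\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=23mm,a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{define}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}

\title{Repetitive Delone sets with no Lipschitz bijection to the lattice,\\ and Feige's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\geq2$ we construct a repetitive Delone set which admits no Lipschitz bijection onto $\Z^d$ and none from $\Z^d$. This answers a question of Viera. The repetitivity function can be taken in $O(r(\log r)^q)$ for any $q>1/d$, and the exponent $1/d$ is optimal. We also prove both conjectured polylogarithmic bounds in Feige's problem: every set of $n^d$ lattice points has a bijection onto $\{1,\dots,n\}^d$ with Lipschitz constant $O((\log n)^{1/d})$, and some sets require a positive power of $\log n$.
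\end{abstract}

\section{Introduction}
The positions of the atoms in a solid are modelled by a Delone set, that is, a subset of $\R^d$ with neither arbitrarily close pairs of points nor arbitrarily large holes. The long-range order of a quasicrystal corresponds to \emph{repetitivity}: each pattern of radius $r$ reappears within some distance $R(r)$ of every point of space \cite{LP}. The more slowly $R$ grows, the more the set resembles a crystal.

A Delone set can also be compared with a crystal as a metric space. It is called \emph{rectifiable} if it admits a bi-Lipschitz bijection with $\Z^d$. Answering a question of Furstenberg and Gromov, Burago and Kleiner \cite{BK} and McMullen \cite{McM} found non-rectifiable Delone sets, and Cortez and Navas \cite{CN} found repetitive ones. Bhat and Dymond \cite{BD1} obtained examples with $R(r)\in O(r(\log r)^q)$ for all $q>2/d$. In the other direction, Inoquio-Renteria and Viera \cite[Theorem B]{IV}, extending \cite{ACG}, showed that such a bound with $q<1/d$ forces rectifiability.

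The obstructions in these works use the Lipschitz condition on both the bijection and its inverse. Viera \cite{V} asked whether one of the two conditions can always be met.

\begin{question}\label{q}
Does every Delone set in $\R^d$ admit a Lipschitz bijection with $\Z^d$?
\end{question}

The strongest result so far is in a second paper of Bhat and Dymond \cite{BD2}, where the question is recorded as open for every $d\geq2$. They construct a set for which the inverse of such a bijection cannot be Lipschitz at any point. Without an assumption on the inverse, the preimage of a ball may consist of pieces lying arbitrarily far apart. These pieces can compensate for each other's irregularities, and they are lost on passing to a scaling limit. We work directly with the discrete sets and answer Question~\ref{q} negatively, in both directions.

\begin{thm}\label{thm:main}
Let $d\geq2$ and $q>\frac1d$. There is a repetitive Delone set $X\subset\R^d$, with repetitivity function $R(r)\in O(r(\log r)^q)$, for which there is no Lipschitz bijection $X\to\Z^d$ and no Lipschitz bijection $\Z^d\to X$. In fact, every Lipschitz injection in either direction omits a relatively dense subset of its target.
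\end{thm}

By \cite[Theorem B]{IV}, the statement fails for every $q<1/d$.

The finite counterpart of Question~\ref{q} is an older problem of Feige \cite[Question 2.12]{MN}. Let $F_n$ be the least number $L$ such that every set of $n^d$ points of $\Z^d$ admits an $L$-Lipschitz bijection onto $[n]^d=\{1,\dots,n\}^d$. Feige asked whether $(F_n)$ is bounded. Dymond, Kalu\v za and Kopeck\'a \cite{DKK} proved that it is not. Their argument gives no rate of growth, and the only known upper bound has been the trivial one, $F_n\leq\sqrt d\,n$. Dymond \cite{D} conjectured polylogarithmic bounds from both sides, and proved an upper bound $O((\log n)^q)$, with $q\geq1$ and $q>3/d$, for random sets. We prove both conjectures.

\begin{thm}\label{thm:feige}
For each $d\geq2$ there are $\alpha,c,C>0$ such that
\[
c(\log n)^{\alpha}\leq F_n\leq C(\log n)^{1/d}\qquad\text{for all }n\geq2.
\]
\end{thm}

On the other hand, the answer to Feige's question becomes positive as soon as a fixed proportion of the points is spare.

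\begin{thm}\label{thm:slack}
Let $d\geq2$, $n\in\N$ and $\epsilon\in(0,1]$. Every finite set $S\subset\Z^d$ with $|S|\geq(1+\epsilon)n^d$ admits a surjection onto $[n]^d$ with Lipschitz constant at most $C(\epsilon^{-2}\log\frac2\epsilon)^{1/d}$, where $C$ depends only on $d$.
\end{thm}

Both negative results come from one local statement.

\begin{define}\label{def:fill}
A subset of $\R^d$ is \emph{standard} if it has one or two points in each cube $z+[0,1)^d$, $z\in\Z^d$. Let $Y,Z$ be standard, $L\in\N_{\geq2}$ and $B_0$ an open ball. We say that $Y$ \emph{$L$-fills} $Z$ in $B_0$ if there are an $L$-Lipschitz mapping $f\colon\R^d\to\R^d$ and a union $\Omega$ of connected components of $f^{-1}(B_0)$ such that $f$ restricts to a bijection $Y\cap\Omega\to Z\cap B_0$.
\end{define}

\begin{thm}\label{thm:local}
Let $d\geq2$ and $q>\frac1d$. There are a standard repetitive Delone set $X\subset\frac12\Z^d$ with $R(r)\in O(r(\log r)^q)$ and a number $\gamma\geq1$ with the following property. If $X$ $L$-fills $\Z^d$, or $\Z^d$ $L$-fills $X$, in a ball of radius $r_0$, then $r_0<\exp(L^\gamma)$.
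\end{thm}

The two deductions are short, so we give them now.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X$ from Theorem~\ref{thm:local}. Let $f$ be an $L$-Lipschitz injection in either direction, with $L\in\N_{\geq2}$, and extend it to $\R^d$ by Kirszbraun's theorem. If no point of the target were omitted in some ball $B_0$ of radius $\exp(L^\gamma)$, then Definition~\ref{def:fill} would hold with $\Omega=f^{-1}(B_0)$, which is impossible.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:feige}]
Take $X$ from Theorem~\ref{thm:local} with $q=1$, and put $\alpha=1/\gamma$ and $L=\lceil2F_n\rceil$. As $F_n\geq1$ and $\alpha\leq1$, we may assume that $n$ is large and $L\leq\log n$. Let $m\leq n$ be the largest integer with $|X\cap[0,m)^d|\leq n^d$, and choose a set $S$ of $n^d$ points with $X\cap[0,m)^d\subseteq S\subseteq X\cap[0,m+1)^d$. Since $2S\subset\Z^d$, some $L$-Lipschitz $f\colon\R^d\to\R^d$ maps $S$ bijectively onto $[n]^d$.

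The shell $\Sigma=[0,m+1]^d\setminus(0,m)^d$ is covered by $O(n^{(d-1)/2})$ balls of radius $\sqrt n$. Hence the $\sqrt n$-neighbourhood of $f(\Sigma)$ has measure $O(L^dn^{d-1/2})=o(n^d)$, and some ball $B_0\subset[1,n]^d$ of radius $\sqrt n$ is disjoint from $f(\Sigma)$. The set $\Omega=(0,m)^d\cap f^{-1}(B_0)$ shows that $X$ $L$-fills $\Z^d$ in $B_0$. Therefore $\frac12\log n<L^\gamma$.
\end{proof}

Theorem~\ref{thm:local} is proved in Sections~\ref{sec:con}--\ref{sec:non}. The argument with a segment of almost maximal stretch goes back to \cite{BK,McM}, and its use on several inverse branches at once to \cite{DKK}. Section~\ref{sec:sheets} is a quantitative, discrete version of the local decomposition of Lipschitz regular mappings into bi-Lipschitz pieces \cite{BoK,DKK}. The main new ingredient is a pattern, present everywhere in $X$ and at many scales, which other parts of $X$ cannot cancel. In Section~\ref{sec:up} we prove the upper bounds by folding an arbitrary set at random until it is almost uniformly distributed.

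\subsection{Notation and preliminaries}
\paragraph{Sets and measures}
The dimension $d\geq2$ is fixed. Positive constants $c,C$ may change between occurrences and, unless stated otherwise, depend only on $d$. We write $\norm{\cdot}$ for the Euclidean norm, $\norm{\cdot}_p$ for the $L^p$ norm, $|A|$ for cardinality, $\leb$ for Lebesgue measure and $g\#\mu$ for the pushforward of $\mu$ by $g$. Balls $B=B(x,r)$ are open, and $\lambda B=B(x,\lambda r)$. The closed $t$-neighbourhood of $A$ is $A^{+t}$. A set is \emph{$t$-separated} if its distinct points are at distance at least $t$.

\paragraph{Delone sets}
A set is \emph{relatively dense} if it meets all balls of some fixed radius, and \emph{Delone} if it is also $t$-separated for some $t>0$. A Delone set $X$ is \emph{repetitive} with \emph{repetitivity function} $R$ if, for all $r>0$ and $x\in X$, every ball of radius $R(r)$ contains a point $x'$ with $X\cap B(x',r)=x'-x+(X\cap B(x,r))$.

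\paragraph{Mappings}
For a continuous $f\colon\R^d\to\R^d$, a bounded open set $U$ and $y\notin f(\partial U)$, we write $\deg(f,U,y)$ for the Brouwer degree. It is locally constant in $y$, is homotopy invariant, vanishes unless $y\in f(U)$, and is additive over disjoint open subsets of $U$ covering $U\cap f^{-1}(y)$. Besides the theorems of Kirszbraun and Hall, we quote three results.

\begin{thm}[a special case of the main theorem of Hyt\"onen and Naor \cite{HN}]\label{thm:HN}
Let $\epsilon\in(0,\frac12]$ and let $f\colon\R^d\to\R^d$ be $L$-Lipschitz. Every closed ball of radius $r$ contains a closed ball $D$ of radius $\varrho\geq r\exp(-\epsilon^{-C})$ such that $\norm{f-A}\leq\epsilon L\varrho$ on $D$ for some affine mapping $A$.
\end{thm}

\begin{lemma}[Rivi\`ere and Ye {\cite[Lemma 1]{RY}}]\label{lem:RY}
For $a\in[\frac14,\frac34]$ there is a Lipschitz homeomorphism $\Phi$ of $[0,1]^d$, equal to the identity on the boundary, with $\Lip(\Phi-\id)\leq C|1-2a|$, whose Jacobian is $2a$ a.e.\ on $\{x_d<\frac12\}$ and $2-2a$ a.e.\ on $\{x_d>\frac12\}$.
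\end{lemma}

\begin{thm}[Calder\'on--Zygmund; see {\cite[Theorem 5.3.3]{Gr}}]\label{thm:CZ}
Let $\psi$ be a bounded, compactly supported measurable function on $\R^d$. Suppose that $|\psi(x)|\leq A\norm x^{-d}$, $\norm{\widehat\psi}_\infty\leq A$, and $\int_{\norm x\geq2\norm y}|\psi(x-y)-\psi(x)|\,dx\leq A$ for all $y$. Then $\norm{\psi*\rho}_p\leq CAp\norm\rho_p$ for all $p\in[2,\infty)$ and $\rho\in L^p(\R^d)$.
\end{thm}

\section{A construction of a repetitive Delone set}\label{sec:con}
Fix an integer $\ell\geq22$. A \emph{label} is a pair $(a,j)\in[2]\times\{0,\dots,\ell\}$; we call $a$ its \emph{colour} and $j$ its \emph{counter}. There are $P=(2\ell+2)^{2^d}$ ways of labelling $\{0,1\}^d$. For $k\geq0$ put
\[
\theta=\frac1{3d(\ell-1)},\qquad N_k=N_*+\lceil k^\theta\rceil,\qquad b_k=N_k^3,\qquad s_0=1,\qquad s_{k+1}=b_ks_k.
\]
Since $3d\ell\theta>1$, we can choose the integer $N_*\geq2P$ so large that
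\begin{equation}\label{eq:sum}
\sum_{k\geq0}b_k^{-d\ell}\leq\frac12.
\end{equation}
A \emph{tile of level $k$} is a cube $s_k(z+[0,1)^d)$ with $z\in\Z^d$. A tile of level $k+1$ is divided into tiles of level $k$, its \emph{children}, whose positions we index by $\{0,\dots,b_k-1\}^d$. The $2^dP$ children with positions in $\{0,\dots,2P-1\}\times\{0,1\}^{d-1}$ are called \emph{exceptional}.

\begin{define}\label{def:good}
A labelling of the tiles of all levels is \emph{consistent} if the following hold for every $k\geq0$ and every tile $W$ of level $k+1$, with label $(a,j)$.
\begin{enumerate}[(A)]
\item If $j<\ell$, the child in position $0$ has label $(a,j+1)$ and all other children have label $(a,0)$.
\item If $j=\ell$, we call $W$ a \emph{test tile}. Its exceptional children display all $P$ labellings of $\{0,1\}^d$ side by side, in a fixed order. For each $z\in[N_k-1]^d$, the children with positions in $N_k^2z+\{0,\dots,N_k-1\}^d$ have label $(2,0)$; their union is called a \emph{bump} of $W$. All remaining children have label $(1,0)$.
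\end{enumerate}
\end{define}

A consistent labelling exists: give all tiles of level at least $n$ the label $(1,0)$, apply the rules downwards, and take a pointwise convergent subsequence as $n\to\infty$. We fix one and define
\[
X=\Z^d\cup\{z+\tfrac12e_1: z\in\Z^d,\ z+[0,1)^d\text{ has colour }2\}.
\]
This is a standard Delone set in $\frac12\Z^d$. The level and label of a tile $T$ determine $X\cap T$ up to translation. Let $\beta_{k,a}\in[1,2]$ be the value of $s_k^{-d}|X\cap T|$ when $T$ has level $k$ and label $(a,0)$.

\paragraph{An aside about counters and bumps}
Listing all $2\times\dots\times2$ arrays along one edge of a tile is the device used for repetitivity in \cite{BD1}. The counter lets the list appear rarely although consecutive levels are close in scale. The proportions of volume taken up by the test tiles in Lemma~\ref{lem:X}(ii) below are summable in $k$, but the proportions they take up of certain lines parallel to $e_1$ are far from summable. This is where $d\geq2$ matters. Finally, bumps are sparse and are all denser than their surroundings, which will prevent them from cancelling one another.

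\begin{lemma}\label{lem:X}
\begin{enumerate}[(i)]
\item $\beta_{k,2}-\beta_{k,1}\geq\frac12$ for all $k$.
\item For each $k$ there is a tile $W$ of level $k+1$ such that $W+s_{k+\ell+2}z$ is a test tile for every $z\in\Z^d$.
\item $X$ is repetitive, with $R(r)\in O\bigl(r(\log r)^{\frac{\ell+3}{d(\ell-1)}}\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take tiles of level $k$ labelled $(1,0)$ and $(2,0)$. Choose the same uniformly random unit tile in each, and follow the labels of its ancestors downwards. Up to the first test tile, the two chains have equal counters and keep the colours $1$ and $2$. Below a test tile they coincide. Thus $\beta_{k,2}-\beta_{k,1}$ is the probability that no test tile is met. If the first one is met at level $i$, then the ancestors of levels $i,\dots,i+\ell-1$ all occupy position $0$, an event of probability at most $b_i^{-d\ell}$. Now use \eqref{eq:sum}.

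(ii) In any tile of level $k+\ell+2$, the child in the corner opposite to position $0$ has counter $0$. Descending from it $\ell$ times through position $0$, we reach a test tile of level $k+1$.

(iii) Let $r\geq1$ and $s_{k-1}<2r\leq s_k$, so that $k\leq2+\log_2r$. Any ball of radius $r$ lies in a $2\times\dots\times2$ array of tiles of level $k$. An array with the same labels occurs in every test tile of level $k+1$, hence in every tile of level $k+\ell+2$. We may therefore take $R(r)=\sqrt d\,s_{k+\ell+2}\leq2\sqrt d\,r\,b_{k+\ell+1}^{\ell+3}$.
\end{proof}

\section{Decomposing a Lipschitz bijection into sheets}\label{sec:sheets}
We show that, over a suitable smaller ball, a mapping as in Definition~\ref{def:fill} has boundedly many inverse branches, each of them Lipschitz over a long range of scales.

\begin{prop}\label{prop:sheets}
There is $C_1=C_1(d)\in\N$ with the following property. Let $Y,Z,L,B_0,f,\Omega$ be as in Definition~\ref{def:fill}, where $B_0$ has radius $r_0$. Put $\Lambda_0=L^{C_1}$ and suppose that $M\geq e^{\Lambda_0}$ and $r_0\geq M^{\Lambda_0}$. Then there are a ball $B_1\subset B_0$ of radius $r_1\geq r_0M^{-\Lambda_0}$ and a partition of $\Omega\cap f^{-1}(B_1)$ into open sets $U_1,\dots,U_K$, with $1\leq K\leq\Lambda_0$, such that for each $i$ we have $f(U_i)=B_1$ and
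\begin{equation}\label{eq:sheet}
\norm{x-x'}\leq\Lambda_0\left(\norm{f(x)-f(x')}+\frac{r_1}M\right)\qquad\text{for all }x,x'\in U_i.
\end{equation}
\end{prop}

Note that a connected subset of $f^{-1}(B_1)$ which meets $U_i$ is then contained in $U_i$.

\begin{proof}
Put $\tau=2\sqrt dL$ and $K_0=2(3L)^d$. For every Borel set $A$ with $A^{+\tau}\subset B_0$ we have
\begin{equation}\label{eq:vol}
\leb(\Omega\cap f^{-1}(A))\leq2\leb(A^{+\tau}).
\end{equation}
Indeed, a unit tile meeting $\Omega\cap f^{-1}(A)$ is mapped into $A^{+\tau/2}$, so it lies in $\Omega$ by connectedness. It contains a point of $Y$. By injectivity there are at most $|Z\cap A^{+\tau/2}|\leq2\leb(A^{+\tau})$ such tiles.

Call a ball $B=B(y,r)$ \emph{admissible} if $r\geq\tau$ and $B\subseteq\frac14B_0$. A \emph{component over $B$} is a connected component of $\Omega\cap f^{-1}(B)$. Balls of radius $r/L$ centred in $\Omega\cap f^{-1}(B)$ lie in $\Omega\cap f^{-1}(2B)$. So, by \eqref{eq:vol}, a $2r/L$-separated subset of $\Omega\cap f^{-1}(B)$ has at most $K_0$ points. A connected set of diameter greater than $2K_0r/L$ contains $K_0+1$ such points. Hence
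\begin{equation}\label{eq:diam}
\diam U\leq K_0r\qquad\text{for every component $U$ over $B$.}
\end{equation}
As $f(\partial U)\cap B=\varnothing$, the degree of $f$ on $U$ is constant on $B$. Call $U$ \emph{essential} if this degree is non-zero. In that case $f(U)=B$, so $U$ contains a ball of radius $r/L$ around a preimage of $y$. The number $\kappa(B)$ of essential components over $B$ is therefore at most $K_0$. If $B'\subseteq B$ is admissible, then by additivity each essential component over $B$ contains an essential component over $B'$. In particular $\kappa(B')\geq\kappa(B)$.

\begin{claim}\label{cl:open}
There is $H=H(d,L)\leq\exp(L^C)$ such that the following holds. If $B$ is admissible with radius $r\geq H\tau$, and a component $U$ over $B$ meets $f^{-1}(\frac12B)$, then $U$ contains an essential component over some admissible ball $B'\subseteq B$ of radius at least $r/H$.
\end{claim}
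\begin{proof}
The set $U$ contains a closed ball of radius $r/(2L)$. Apply Theorem~\ref{thm:HN} to it, with $\epsilon$ to be chosen below, obtaining a closed ball $D\subset U$ with centre $x$ and radius $\varrho$, and an affine mapping $A$. Put $\delta=\epsilon L\varrho$ and $H=2\epsilon^{-1}\exp(\epsilon^{-C})$, so that $\delta\geq r/H\geq\tau$.

Let $\sigma$ be the least singular value of the linear part of $A$. The set $f(D)^{+\tau}$ lies in a ball of radius $2L\varrho$ and in a slab of width $2\sigma\varrho+4\delta$. By \eqref{eq:vol}, $\leb(D)\leq2(4L\varrho)^{d-1}(2\sigma\varrho+4\delta)$. Thus $\sigma\varrho+2\delta\geq c_0L^{1-d}\varrho$ for some $c_0=c_0(d)\in(0,1)$. Choosing $\epsilon=c_0L^{-d}/5$ gives $\sigma\varrho\geq3\delta$.

Consequently, on $\partial D$ the linear homotopy from $A$ to $f$ avoids $B'=B(A(x),\delta)$, and $f$ has degree $\pm1$ on the interior of $D$ at all points of $B'$. In particular $B'\subseteq f(D)\subseteq B$. The components over $B'$ which meet $D$ do not meet $\partial D$, and by additivity one of them is essential.
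\end{proof}

Take $C_1$ so large that $\Lambda_0\geq3K_0+5$ and $e^{\Lambda_0}\geq\max\{H,32,4\tau\}$. For $0\leq j\leq K_0+1$ put $\varrho_j=\frac14r_0M^{-3j}\geq\tau$, and let $\kappa_j$ be the maximum of $\kappa$ over admissible balls of radius $\varrho_j$. For some $j\leq K_0$ we have $\kappa_{j+1}\leq\kappa_j$. Choose an admissible ball $B_*$ of radius $\varrho_j$ with $\kappa(B_*)=\kappa_j=:K$, and let $U_1^*,\dots,U_K^*$ be the essential components over it. By monotonicity, every ball $B\subseteq B_*$ of radius at least $\varrho_{j+1}$ has $\kappa(B)=K$. Each $U_i^*$ therefore contains exactly one essential component over $B$.

Set $B_1=\frac18B_*$, $r_1=\varrho_j/8$ and $U_i=U_i^*\cap f^{-1}(B_1)$, noting that $r_1/M\geq H\varrho_{j+1}$. Let $B\subseteq B_*$ have radius at least $r_1/M$. Then \emph{every component over $B$ which meets $f^{-1}(\frac12B)$ is essential}. Otherwise Claim~\ref{cl:open} would give a ball $B'\subseteq B$ of radius at least $\varrho_{j+1}$ with $\kappa(B')\geq K+1$.

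Taking $B=B_*$, we see that the sets $U_i$ cover $\Omega\cap f^{-1}(B_1)$. This set is non-empty, since $B_1$ meets $Z$, so $K\geq1$. Finally, given $x,x'\in U_i$, take $B=B(f(x),r)\subseteq B_*$ with $r=2\norm{f(x)-f(x')}+r_1/M$. The components over $B$ containing $x$ and $x'$ are essential and lie in $U_i^*$, so they coincide. Now \eqref{eq:diam} gives \eqref{eq:sheet}.
\end{proof}

\section{Non-existence of Lipschitz bijections}\label{sec:non}
We now combine the previous two sections. First we find a test tile on which all the inverse branches are almost affine in the direction $e_1$. Then we count the preimages of two balls, one corresponding to a bump and the other to a point beside it.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose $\ell\geq22$ with $\frac{\ell+3}{d(\ell-1)}\leq q$ and let $X$ be the set of Section~\ref{sec:con}. Its repetitivity is given by Lemma~\ref{lem:X}(iii). In this proof constants may depend on $X$.

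Suppose that $Y$ $L$-fills $Z$, by means of $f$ and $\Omega$, in a ball of radius $r_0=e^u$ with $u\geq L^\gamma$. Here $(Y,Z)$ is either $(X,\Z^d)$ (Case I) or $(\Z^d,X)$ (Case II). Since $L\geq2$, a large choice of $\gamma$ ensures that $u$ is large and that any fixed finite list of inequalities of the form $CL^C\leq u^c$ holds. We use this without further comment.

Apply Proposition~\ref{prop:sheets} with $M=\exp(u^{19/20})$, obtaining $B_1=B(y_1,r_1)$ and $U_1,\dots,U_K$. Put $t=r_1/M$, so that $t\geq e^{u/3}$. Choose any mappings $h_i\colon B_1\to U_i$ with $f\circ h_i=\id$. In Case I let $g_0=f$ and $x_1=h_1(y_1)$. In Case II let $g_0=\id$ and $x_1=y_1$. The ball $D=B(x_1,r_1/(2L))$ satisfies $g_0(D)\subseteq\frac12B_1$, and in Case I we have $D\subseteq U_1$. On $D$ define
\[
g_i=h_i\circ g_0\quad(i\in[K]),\qquad G=(g_0,g_1,\dots,g_K)\colon D\to\R^{d(K+1)}.
\]
Put $\Lambda=20dL\Lambda_0^2$. From \eqref{eq:sheet} and $f\circ g_i=g_0$ we get, for $x,x'\in D$ and $i\in[K]$,
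\begin{equation}\label{eq:G}
\norm{G(x)-G(x')}\leq\Lambda(\norm{x-x'}+t),\qquad\norm{x-x'}\leq\Lambda(\norm{g_i(x)-g_i(x')}+t).
\end{equation}

\begin{claim}\label{cl:flat}
There are $k\geq\sqrt u$ with $s_k\geq t$, a test tile $W\subset D$ of level $k+1$ and a vector $v$ such that
\[
\norm{G(x+ns_ke_1)-G(x)-ns_kv}\leq\Lambda^2s_k\qquad\text{whenever $n\in\Z$ and $x,\,x+ns_ke_1\in W$.}
\]
\end{claim}
\begin{proof}
If $s_k\leq r_0$ then $k\leq u$. Since $\ell\geq22$ and $d\geq2$ imply $\frac{\ell+d+4}{d(\ell-1)}\leq\frac23$, for such $k$ we have
\begin{equation}\label{eq:ratio}
b_k^{d+2}\,\frac{s_{k+\ell+2}}{s_k}\leq b_{k+\ell+1}^{\ell+d+4}\leq Cu^{2/3}.
\end{equation}
In particular $b_k\leq u$. Let $m=\lceil u^{9/10}\rceil$. As $u^{3m+3}\leq M$, we can select terms $\lambda_0<\dots<\lambda_m$ of the sequence $(s_k)$ with
\[
t\leq\lambda_0\leq ut,\qquad u^2\leq\lambda_j/\lambda_{j-1}\leq u^3,\qquad\lambda_m\leq r_1/u^2.
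\]
For $0\leq j\leq m$ set
\[
D_j=B\left(x_1,\Bigl(2-\frac jm\Bigr)\frac{r_1}{8L}\right),\qquad\mu_j=\sup_{x\in D_j}\frac{\norm{G(x+\lambda_je_1)-G(x)}}{\lambda_j}\leq2\Lambda.
\]
The radii of consecutive balls $D_j$ differ by at least $2\lambda_m$. By telescoping, $\mu_{j-1}^2\leq\mu_j^2+4\Lambda^2/m$ for some $j\in[m]$. Choose $x^*\in D_j$ such that $v=(G(x^*+\lambda_je_1)-G(x^*))/\lambda_j$ satisfies $\norm v^2\geq\mu_{j-1}^2-5\Lambda^2/m$.

Write $\lambda_{j-1}=s_k=s$ and $Q=s_{k+\ell+2}$. From $e^{u/3}\leq s_k\leq u^k$ we get $k\geq\sqrt u$. By \eqref{eq:ratio}, $Q\leq Cu^{-4/3}\lambda_j$; in particular $Q$ divides $\lambda_j$. By Lemma~\ref{lem:X}(ii) there is a tile $W_0\subset B(x^*,\sqrt dQ)$ of level $k+1$ all of whose translates by $Q\Z^d$ are test tiles.

Let $\Delta(x)=(G(x+se_1)-G(x))/s$ and fix $p\in W_0$. The points $p+nse_1$ with $0\leq n<\lambda_j/s$ lie in $D_{j-1}$, so $\norm\Delta\leq\mu_{j-1}$ at each of them. The mean of $\Delta$ over these points is $(G(p+\lambda_je_1)-G(p))/\lambda_j$. By \eqref{eq:G} it differs from $v$ by at most $2\Lambda(\sqrt dQ+t)/\lambda_j\leq\Lambda/m$. Expanding the square, the mean of $\norm{\Delta-v}^2$ over these points is at most
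\[
\mu_{j-1}^2-\norm v^2+2\norm v\Lambda/m\leq9\Lambda^2/m.
\]
Now keep only those $n$ which are multiples of $Q/s$, and sum over the $b_k^d$ points $p\in W_0\cap s\Z^d$. We find a test tile $W=W_0+nse_1\subset D_{j-1}$ with
\[
\sum_{p\in W\cap s\Z^d}\norm{\Delta(p)-v}^2\leq\frac{9\Lambda^2b_k^dQ}{ms}\leq b_k^{-2},
\]
where the last step uses \eqref{eq:ratio}. Adding up fewer than $b_k$ increments gives the claimed inequality for $x\in s\Z^d$, with $s$ on the right-hand side. Replacing a general $x$ by the corner of its tile of level $k$ costs at most a further $2\Lambda(\sqrt d+1)s$.
\end{proof}

Fix $k$ and $W$ from the claim, and write $s=s_k$ and $N=N_k$. As $N\geq u^{\theta/2}$, we may assume that $N$ exceeds any fixed power of $\Lambda$. From now on, a bump means a bump of a test tile of level $k+1$.

\begin{claim}\label{cl:bump}
There are points $x^+,x^-\in W$ with $x^+-x^-\in s\Z e_1$ such that:
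\begin{enumerate}[(i)]
\item the balls $B(x^+,Ns/2)$ and $B(x^-,Ns/2)$ are covered by children of $W$ labelled $(2,0)$ and $(1,0)$ respectively;
\item for each $i\in[K]$, the balls $B(g_i(x^+),Ns)$ and $B(g_i(x^-),Ns)$ lie in the same tile of level $k+1$, and the second one meets no bump.
\end{enumerate}
\end{claim}
\begin{proof}
The centres of the $(N-1)^d$ bumps of $W$ are $N^2s$-separated. By \eqref{eq:G}, their images under $g_i$ are at mutual distance at least $\delta=N^2s/(2\Lambda)$, and lie in at most $C\Lambda^{2d}$ tiles of level $k+1$. Such a tile has sidelength $N^3s$, so at most $C(\Lambda N)^{d-1}$ of the images in it are within $\delta$ of its boundary. Summing over $i$, at most $C\Lambda^{3d}N^{d-1}<(N-1)^d$ centres are affected. Since $\delta\geq3\Lambda^4Ns$, there is a centre $x^+$ such that each ball $O_i=B(g_i(x^+),3\Lambda^4Ns)$ lies in a single tile of level $k+1$. As $\diam O_i<(N^2-N)s$, this ball meets at most one bump.

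Consider the candidates $p_j=x^++j\Lambda^2Nse_1$ for $x^-$, where $j\in[K+1]$. Each satisfies (i), because $\Lambda^2Ns\leq\norm{p_j-x^+}\leq\Lambda^3Ns\leq N^2s/2$. By \eqref{eq:G}, $B(g_i(p_j),Ns)\subset O_i$. If two of these balls, with the same $i$, met a bump, then \eqref{eq:G} would give $\Lambda^2Ns\leq\Lambda(3+\sqrt d)Ns$, which is false. So each $i\in[K]$ excludes at most one candidate, and at least one remains.
\end{proof}

Let $(p,p')$ be either $(x^-,x^+)$ or $(x^+,x^-)$, and put
\[
\varrho=Ns/\Lambda^2,\qquad B=B(g_0(p),\varrho),\qquad B'=B(g_0(p'),\varrho+\Lambda^4s).
\]
Both balls lie in $B_1$. For $i\in[K]$, let $\mc T_i$ be the family of tiles of level $k$ meeting $U_i\cap f^{-1}(B)$, and choose $w_i\in s\Z^d$ within $\sqrt ds$ of $g_i(p')-g_i(p)$.

\begin{claim}\label{cl:shift}
For $T\in\mc T_i$ we have $T\subset B(g_i(p),Ns/4)$ and $T+w_i\subset B(g_i(p'),Ns/4)\cap U_i\cap f^{-1}(B')$.
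\end{claim}
\begin{proof}
Take $\xi\in T\cap U_i$ with $f(\xi)\in B$. By \eqref{eq:sheet}, $\norm{\xi-g_i(p)}\leq\Lambda(\varrho+t)\leq Ns/8$. This gives the two inclusions in balls of radius $Ns/4$.

Let $z=h_1(f(\xi))$ in Case I and $z=f(\xi)$ in Case II. Then $g_0(z)=f(\xi)$ and, using \eqref{eq:sheet} in Case I, $\norm{z-p}\leq Ns/8$. So $z$ and $z'=z+p'-p$ both lie in $W$, and Claim~\ref{cl:flat} yields
\[
\norm{G(z')-G(z)-G(p')+G(p)}\leq2\Lambda^2s.
\]
The component $g_0$ gives $\norm{g_0(z')-g_0(p')}<\varrho+2\Lambda^2s$. The component $g_i$, together with $\norm{g_i(z)-\xi}\leq\Lambda t$, gives $T+w_i\subset B(g_i(z'),3\Lambda^2s)$. The image of this last ball under $f$ lies in $B(g_0(z'),3\Lambda^3s)\subset B'$. As the ball is connected and its centre is in $U_i$, it lies in $U_i$.
\end{proof}

The tiles in the families $\mc T_i$ cover $\Omega\cap f^{-1}(B)$. By Claim~\ref{cl:shift}, the translates $T+w_i$ are pairwise disjoint subsets of $\Omega\cap f^{-1}(B')$. Since $f\colon Y\cap\Omega\to Z\cap B_0$ is a bijection,
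\begin{equation}\label{eq:count}
|Z\cap B'|-|Z\cap B|\ \geq\ \sum_{i=1}^K\sum_{T\in\mc T_i}\bigl(|Y\cap(T+w_i)|-|Y\cap T|\bigr).
\end{equation}

\emph{Case I.} Take $(p,p')=(x^-,x^+)$. Since $Z=\Z^d$, the left-hand side of \eqref{eq:count} is at most $C\Lambda^4s\varrho^{d-1}$. By Claims~\ref{cl:bump}(ii) and~\ref{cl:shift}, $T$ and $T+w_i$ are children of the same tile, and $T$ is not in a bump. If neither is exceptional, then both have counter $0$ and the colour of $T$ is at most that of $T+w_i$, so the corresponding term is non-negative. There remain at most $2^{d+1}P$ terms for each $i$, each at least $-s^d$.

For $i=1$ we can say more. By \eqref{eq:sheet}, $g_1$ moves points by at most $\Lambda t\leq Ns/4$. So Claim~\ref{cl:bump}(i) shows that $T$ has label $(1,0)$ and $T+w_1$ has label $(2,0)$, and by Lemma~\ref{lem:X}(i) the term is at least $s^d/2$. Moreover, the tiles of $\mc T_1$ cover $B(x^-,\varrho/L)$. Altogether,
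\[
C\Lambda^4s\varrho^{d-1}\geq c(\varrho/L)^d-CKs^d.
\]

\emph{Case II.} Take $(p,p')=(x^+,x^-)$. Since $Y=\Z^d$, the right-hand side of \eqref{eq:count} vanishes. The tiles of level $k$ meeting $B$ have label $(2,0)$ and those meeting $B'$ have label $(1,0)$. By Lemma~\ref{lem:X}(i),
\[
0\leq\beta_{k,1}\leb(B(0,\varrho+2\Lambda^4s))-\beta_{k,2}\leb(B(0,\varrho-\sqrt ds))\leq C\Lambda^4s\varrho^{d-1}-c\varrho^d.
\]

In both cases $N=\Lambda^2\varrho/s\leq C\Lambda^{d+6}$. For $\gamma$ large enough this contradicts $N\geq u^{\theta/2}$.
\end{proof}

\section{Upper bounds in Feige's problem}\label{sec:up}
For random sets, which are already well distributed, Dymond \cite{D} combined Lemma~\ref{lem:RY} with Hall's theorem, following \cite{RY,McM}. We reach a similar position for an arbitrary set by making the mapping random.

Fix a finite non-empty set $S\subset\Z^d$ and integers $1\leq h\leq n$. Put
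\[
E=h^{-1}(S+[0,1)^d),\qquad V=\leb(E)=|S|/h^d.
\]
Let $\Pi\colon\R^d\to[0,1]^d$ be the folding $\Pi(x)_i=\dist(x_i,2\Z)$, and let $\chi(x)=\max\{0,1-2\dist(x,[0,1]^d)\}$. Let $(\xi_z)_{z\in\Z^d}$ be independent and uniformly distributed in $[0,2]^d$. With $H=2^{d+4}\sqrt d$, define
\[
g(x)=x+\sum_{z\in\Z^d}\chi\Bigl(\frac xH-z\Bigr)\xi_z,\qquad\Gamma=\Pi\circ g,\qquad\nu=\Gamma\#(\leb|_E).
\]
At most $2^d$ terms of the sum are non-zero at any point, so $\Lip(g-\id)\leq\frac12$. Hence $g$ is $2$-bi-Lipschitz, $\Gamma$ is $2$-Lipschitz, and $\nu$ is an absolutely continuous measure of mass $V$ on $[0,1]^d$.

\begin{lemma}\label{lem:conc}
Let $\psi$ be a bounded Borel function vanishing outside $[0,1]^d$, with $\int\psi\,d\leb=0$ and $\norm{\psi*\rho}_p\leq p\norm\rho_p$ for all $p\in[2,\infty)$ and $\rho\in L^p(\R^d)$. Then for $\eta\in(0,1]$,
\[
\mathbb P\left(\Bigl|\int\psi\,d\nu\Bigr|>\eta V\right)\leq2^{d+1}\exp(-c\eta^2V).
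\]
\end{lemma}
\begin{proof}
Let $E_z=E\cap H(z+[0,1)^d)$ and $T_z=\int_{E_z}\psi\circ\Gamma\,d\leb$, so that $\int\psi\,d\nu=\sum_zT_z$. Fix a coset $\mc C$ of $2\Z^d$ in $\Z^d$ and condition on all $\xi_w$ with $w\notin\mc C$. For $z\in\mc C$, the restriction of $g-\xi_z$ to $E_z$ is then a fixed $2$-bi-Lipschitz mapping. It pushes $\leb|_{E_z}$ forward to a measure with density $\rho_z\leq2^d$, supported on a set of diameter at most $C$, and
\[
T_z=\int\psi(\Pi(x+\xi_z))\rho_z(x)\,dx.
\]
These variables are conditionally independent. They have mean zero, because $\Pi(x+\xi_z)$ is uniform on $[0,1]^d$ for each $x$. On the relevant bounded region, $\psi\circ\Pi$ is a.e.\ a sum of at most $C$ isometric copies of $\psi$. So for $p\geq2$ the hypothesis gives
\[
\mathbb E|T_z|^p\leq(Cp)^p\norm{\rho_z}_p^p\leq(Cp)^p\leb(E_z).
\]
Expanding the exponential, $\mathbb Ee^{\lambda T_z}\leq\exp(C\lambda^2\leb(E_z))$ for $|\lambda|\leq c$. Markov's inequality, with $|\lambda|$ a small multiple of $\eta$, shows that $|\sum_{z\in\mc C}T_z|>2^{-d}\eta V$ has probability at most $2\exp(-c\eta^2V)$. Now sum over the $2^d$ cosets.
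\end{proof}

By a \emph{cell} we mean one of the $h^d$ closed cubes of sidelength $1/h$ into which $[0,1]^d$ is divided.

\begin{lemma}\label{lem:hall}
Fix an outcome of $\Gamma$. Let $\Phi\colon[0,1]^d\to[0,1]^d$ be $\lambda$-Lipschitz, where $\lambda\geq1$. Suppose that $\mc G$ is a family of cells whose images under $\Phi$ cover $[0,1]^d$, and that $n^d\leb(\Phi(I))\leq h^d\nu(I)$ for all $I\in\mc G$. Then there is a surjection $S\to[n]^d$ with Lipschitz constant at most $C\lambda n/h$.
\end{lemma}
\begin{proof}
The mapping $f_0(x)=n\Phi(\Gamma(x/h))$ is $2\lambda n/h$-Lipschitz. Let $A\subseteq[n]^d$, and let $U$ be the union of those $I\in\mc G$ for which $n\Phi(I)$ meets $A-[0,1]^d$. The sets $n\Phi(I)$ in question cover $A-[0,1]^d$, so $|A|\leq h^d\nu(U)$. Hence, for at least $|A|$ points $x\in S$, the set $\Gamma(h^{-1}(x+[0,1)^d))$ meets $U$. Each such $x$ has $\dist(f_0(x),A)\leq\delta:=4\sqrt d\lambda n/h$.

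By Hall's theorem there are distinct points $x_y\in S$, $y\in[n]^d$, with $\norm{f_0(x_y)-y}\leq\delta$. Put $f(x_y)=y$, and for the remaining $x\in S$ let $f(x)$ be a point of $[n]^d$ nearest to $f_0(x)$. Then $\norm{f-f_0}\leq\delta$ on the $1$-separated set $S$, so $\Lip(f)\leq2\lambda n/h+2\delta$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:feige}]
Let $|S|=n^d$ and $V_0=C_2\log n$, with $C_2=C_2(d)$ large. If $n<2V_0^{1/d}$ then any bijection will do. Otherwise choose $h=2^m$ with $V_0^{1/d}\leq n/h<2V_0^{1/d}$, so that $V\geq V_0$.

Halve $[0,1]^d$ repeatedly, cycling through the coordinates, until the cells are reached. Each cell determines a chain of boxes $[0,1]^d=I_0\supset I_1\supset\dots\supset I_{dm}$. For such a chain and any choice of signs, consider
\[
\psi=\sum_{j=1}^{dm}\pm\psi_j,\qquad\psi_j=\frac{\mathbf 1_{I_j}}{\leb(I_j)}-\frac{\mathbf 1_{I_{j-1}}}{\leb(I_{j-1})}.
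\]
Translate so that $0\in I_{dm}$, and let $\delta_j=\diam I_{j-1}$, which is comparable to $2^{-j/d}$. The function $\psi_j$ has integral zero, is bounded by $C\delta_j^{-d}$, vanishes where $\norm x>\delta_j$, and satisfies $\norm{\psi_j(\cdot-y)-\psi_j}_1\leq C\norm y/\delta_j$. It follows that
\[
|\widehat{\psi_j}(\zeta)|\leq C\min\{\delta_j\norm\zeta,(\delta_j\norm\zeta)^{-1}\}.
\]
Also, $\psi_j(x-y)=\psi_j(x)=0$ if $\norm x\geq2\norm y$ and $\delta_j<\norm y$. Summing geometric series, we see that $\psi$ satisfies the hypotheses of Theorem~\ref{thm:CZ} with $A\leq C$. Thus Lemma~\ref{lem:conc} applies to $c\psi$.

There are $h^d2^{dm}\leq n^{2d}$ functions $\psi$. If $C_2$ is large enough, some outcome has $|\int\psi\,d\nu|\leq V/2$ for all of them. Writing $\beta(I)=\nu(I)/\leb(I)$, this says that
\begin{equation}\label{eq:chain}
\sum_{j=1}^{dm}|\beta(I_j)-\beta(I_{j-1})|\leq\frac V2\qquad\text{for every chain.}
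\end{equation}
As $\beta(I_0)=V$, all the numbers $\beta(I)$ lie in $[V/2,3V/2]$.

Let $I$ be one of our boxes other than a cell, with halves $I'$ and $I''$. Its sidelengths differ by a factor of at most $2$. So Lemma~\ref{lem:RY} gives a homeomorphism $\Phi_I$ of $I$, fixing $\partial I$ pointwise, with Jacobian $\beta(I')/\beta(I)$ on $I'$ and $\beta(I'')/\beta(I)$ on $I''$, and with
\[
\Lip(\Phi_I)\leq1+C|\beta(I')-\beta(I)|/V=1+C|\beta(I'')-\beta(I)|/V.
\]
The mappings of each generation glue to a homeomorphism of $[0,1]^d$. Let $\Phi$ be the composition of these homeomorphisms, with the finest applied first. On a cell $I_{dm}$ we have $\Phi=\Phi_{I_0}\circ\dots\circ\Phi_{I_{dm-1}}$. By \eqref{eq:chain}, $\Phi$ is $C$-Lipschitz on each cell, hence on $[0,1]^d$. The Jacobians telescope, so each cell $I$ has $\leb(\Phi(I))=\nu(I)/V=(h/n)^d\nu(I)$. Lemma~\ref{lem:hall} now gives a surjection $S\to[n]^d$, necessarily bijective, with Lipschitz constant at most $Cn/h\leq C(\log n)^{1/d}$.
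\end{proof}

For Theorem~\ref{thm:slack} we can afford only a bounded number of layers, so some cells will receive too little mass. We collapse those cells. The possibility of doing so is Laczkovich's problem on Lipschitz images of sets of positive measure, solved in all dimensions by G\'asp\'ar \cite{Ga} using proximal mappings. The next lemma is a form of that result, and no novelty is claimed for it. We include a short proof, in the manner of the classical constructions of Alexandrov and Pogorelov for the Monge--Amp\`ere equation.

\begin{lemma}\label{lem:collapse}
Let $\eta\in(0,1)$ and let $U\subseteq[0,1]^d$ be compact with $\leb([0,1]^d\setminus U)<\eta^d$. Then some $1$-Lipschitz mapping $\Theta\colon[0,1]^d\to[0,1-\eta]^d$ maps $U$ onto $[0,1-\eta]^d$.
\end{lemma}
\begin{proof}
Let $A\subset[0,1-\eta]^d$ be finite and non-empty. For $w\in[0,\infty)^A$ and $a\in A$ put
\[
J_a(w)=\{\xi\in[0,\eta]^d:\langle\xi,a\rangle+w_a\geq\langle\xi,b\rangle+w_b\text{ for all }b\in A\setminus\{a\}\},
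\]
and define $J_a^\circ(w)$ in the same way with strict inequalities. If $\xi\in J_a(w)$ and $\zeta\in J_b(w)$ then $\langle\xi-\zeta,a-b\rangle\geq0$, so
\begin{equation}\label{eq:exp}
\norm{(a+\xi)-(b+\zeta)}\geq\norm{a-b}.
\end{equation}
The sets $a+J_a^\circ(w)$ are therefore disjoint subsets of $[0,1]^d$ of total measure $\eta^d$, and at least one of them meets $U$.

Let $\mc W$ be the set of those $w$ such that $w_a=0$ whenever $a+J_a^\circ(w)$ meets $U$. It is closed and contains $0$. It is also bounded: for $w\in\mc W$ some $a$ has $w_a=0$ and $J_a(w)\neq\varnothing$, whence $w_b\leq d$ for all $b$. Choose $w\in\mc W$ maximising $\sum_aw_a$. If some $a+J_a(w)$ were disjoint from $U$, then by compactness it would remain so after a small increase of $w_a$. The other sets $J_b^\circ(w)$ can only shrink, so this would contradict maximality.

We may thus pick $x_a\in U\cap(a+J_a(w))$ for each $a$. By \eqref{eq:exp}, $x_a\mapsto a$ is a well-defined $1$-Lipschitz mapping. Extend it by Kirszbraun's theorem and compose with the nearest point projection onto $[0,1-\eta]^d$. Letting $A$ increase to a dense set, we obtain $\Theta$ as a uniform limit along a subsequence.
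\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slack}]
Put $\eta=\epsilon/(2d+2)$, so that $(1-\eta)^{d+1}(1+\epsilon)\geq1$. Let $V_0=C_3\epsilon^{-2}\log\frac2\epsilon$, with $C_3=C_3(d)$ large. If $n<2V_0^{1/d}$ then any surjection will do. Otherwise choose $h$ with $V_0^{1/d}\leq n/h<2V_0^{1/d}$, so that $V\geq V_0$.

Let $\mc G$ be the family of cells $I$ with $h^d\nu(I)\geq(1-\eta)V$. By Young's inequality, Lemma~\ref{lem:conc} applies to $\psi=\frac12(h^d\mathbf 1_I-\mathbf 1_{[0,1]^d})$. So, if $C_3$ is large enough, each cell lies outside $\mc G$ with probability less than $\eta^d$. Fix an outcome for which the cells outside $\mc G$ have total measure less than $\eta^d$. Apply Lemma~\ref{lem:collapse} to $U=\bigcup\mc G$ and set $\Phi=\Theta/(1-\eta)$. Then $\Phi(U)=[0,1]^d$, and for $I\in\mc G$,
\[
n^d\leb(\Phi(I))\leq\frac{n^d}{(1-\eta)^dh^d}\leq(1-\eta)V\leq h^d\nu(I).
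\]
Lemma~\ref{lem:hall}, with $\lambda=2$, completes the proof.
\end{proof}

Theorem~\ref{thm:feige} determines $\log F_n$ up to a constant factor for large $n$, but it does not determine the exponent of $\log n$. The value of $\alpha$ given by our proof is far below $1/d$, and we do not know whether the upper bound is sharp.

\end{document}
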